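\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
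\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\sT}{\mathsf T}

\begin{document}

\title{Uniqueness in law for catalytic reaction--diffusion SPDEs with mutation, immigration and space--time white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider systems of stochastic heat equations on an interval in which each type branches at a rate that is affine in the densities of the other types. The noise is white in space and time, and the mutation and immigration rates are arbitrary bounded functions. We prove existence and uniqueness in law for mutually catalytic branching with any number of types, starting from any H\"older state of positive total density. We prove the same for every catalytic network, cyclic ones included, in which all types also branch spontaneously. No duality and no relation between drift and noise is needed. The proof bounds the iterated differences, of all orders, of the semigroup of an approximating particle system. Its main tool is a coupling in which small perturbations branch faster than the population around them.
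\end{abstract}

\section{Introduction}\label{sec:intro}

In a catalytic branching system, the density of one population sets the branching rate of another. Dawson and Perkins \cite{DP98} introduced the mutually catalytic pair, with noise coefficient $\sqrt{u_1u_2}$ in both equations. Fleischmann and Xiong \cite{FX} introduced its cyclic version with $K$ types. In one space dimension these models are systems of stochastic heat equations driven by space--time white noise, and the basic difficulty is uniqueness. For two types it was obtained by Mytnik \cite{Mytnik} from a self-duality. That duality rests on a symmetry between the types, which the mutation and growth rates must respect, and no analogue is known for three or more types. Fleischmann and Xiong therefore worked with a Markov selection.

More is known when the noise is less singular. For catalytic networks without space, uniqueness in law was proved by Dawson and Perkins \cite{DP06} and by Kliem \cite{Kliem}, building on work on super-Markov chains \cite{ABBP}. Xiong and Xu \cite{XXsde} obtained pathwise uniqueness for cyclic diffusions with sufficient inward drift. In \cite{XXspde}, which is the starting point of this paper, they treated the cyclic SPDE on an interval with mutation, immigration and trace-class noise. Their condition is that the mutation rate from the catalyst exceed one quarter of the diagonal of the noise covariance. For white noise that diagonal is infinite.

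With white noise, uniqueness in law is the natural goal. Pathwise uniqueness holds for scalar equations with H\"older exponent above $3/4$ \cite{MP}, but it fails for super-Brownian motion on the line, with immigration \cite{Chen} and without it \cite{LiSun}. Two recent results give uniqueness in law without duality. Han \cite{Han} treats scalar equations with a nondegenerate H\"older coefficient. Li, Xiong and Yang \cite{LXY} treat a single population with a density-dependent branching rate. Neither applies to a catalytic system, where the noise of a type can vanish because that type is absent or because its catalysts are.

We study the system
\begin{equation}\label{eq:spde}
\partial_tu_i=\frac12\Delta_Nu_i+\sum_{j=1}^Kq_{ij}(x)u_j+\theta_i(x)+\sqrt{u_i\,\gamma_i(u)}\;\dot W_i,
\qquad \gamma_i(r)=c_{i0}+\sum_{j=1}^Kc_{ij}r_j,
\end{equation}
for $i=1,\ldots,K$ and $x\in[0,1]$. Here $\Delta_N$ is the Neumann Laplacian and the $\dot W_i$ are independent space--time white noises. The drift is that of \cite{XXspde}. The constant $c_{i0}$ is a spontaneous branching rate, and $c_{ij}>0$ means that type $j$ catalyzes type $i$.

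Theorem~\ref{thm:main} gives well-posedness in law in two cases. In the first, all types catalyze one another. For $K=2$ this is the equation of \cite{XXspde} with white noise and no gap condition. For $K\ge3$ it appears to be the first uniqueness theorem for a white-noise system of purely catalytic types with feedback. In the second case the network is arbitrary and the spontaneous rates are positive, however small. Both cases follow from Theorem~\ref{thm:local}, which holds under a reciprocity condition on the network. The one-directional cycle with $K\ge3$ and no spontaneous branching does not satisfy this condition. Its uniqueness problem, recorded as open in \cite{XXsde}, is not settled here.

We outline the proof. Let $a_m$ bound the $m$th derivatives of a solution of the backward equation. Differentiating in the direction of type $j$ produces the term $c_{ij}u_iD_i^2$, which loses a derivative. We represent a perturbation of type $j$ as a small branching cluster and stop it when its mass reaches $1/\lambda$. This removes a derivative at the price $\lambda$. Up to that time, the integral of $\gamma_j$ along a typical line of descent is of order $1/\lambda$. Reciprocity gives $c_{ij}u_i\le C\gamma_j$, which suggests
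\[
a_m\lesssim\lambda a_{m-1}+\lambda^{-1}a_{m+1}.
\]
This is only an interpolation inequality. To improve it, we let the cluster exchange particles with the surrounding population wherever that population is not too small. The cluster then branches faster by a power of $\lambda$, while the laws being compared do not change. Where no exchange is possible, we show that either the loss term is small or it creates two perturbations for which exchange is possible. A counting argument then shows that the derivatives for the approximating system grow at most like a small power of the inverse mesh. This is enough to identify the law of every solution.

Several ingredients are classical. Uniqueness for degenerate diffusions by derivative estimates goes back to Ethier \cite{Ethier}, and couplings are used to bound iterated differences of a semigroup in Stein's method \cite{Barbour}. Our exchange of particles is a form of reflection coupling \cite{LR}. We also use size-biasing along a spine \cite{LPP}, the Poisson representation \cite{GC}, and Mueller's positivity argument \cite{Mueller}.

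Section~\ref{sec:framework} states the results. Section~\ref{sec:approx} introduces the particle system, and Section~\ref{sec:coupling} constructs the coupling. Section~\ref{sec:derivatives} proves the derivative estimates, and Section~\ref{sec:law} deduces the main theorems. Existence and positivity are proved in the appendix.

\section{Preliminaries and main results}\label{sec:framework}

Let $I=[0,1]$. We write $\ip{\cdot}{\cdot}$ and $\|\cdot\|_2$ for the inner product and norm of $L^2(I)$, and $[\cdot]_\alpha$ for the $\alpha$-H\"older seminorm. Let $P_t$ be the semigroup of $\frac12\Delta_N$, with kernel $p_t$, and put
\[
b_i(x,r)=\sum_{j=1}^Kq_{ij}(x)r_j+\theta_i(x).
\]

\begin{assumption}\label{ass:coef}
The constants $c_{ij}$, $1\le i\le K$, $0\le j\le K$, are nonnegative, and $c_{ii}=0$. The functions $q_{ij}$ and $\theta_i$ belong to $L^\infty(I)$, with $\theta_i\ge0$ and $q_{ij}\ge0$ for $i\ne j$.
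\end{assumption}

\begin{definition}
A weak solution of \eqref{eq:spde} consists of a filtered probability space, independent white noises $W_i$ relative to its filtration $(\cF_t)$, and a continuous adapted process $u$ with values in $C(I;\R_+^K)$ such that
\begin{align*}
u_i(t,x)=P_tu_{i,0}(x)&+\int_0^t\!\int_Ip_{t-s}(x,y)\,b_i(y,u(s,y))\dd y\dd s\\
&+\int_0^t\!\int_Ip_{t-s}(x,y)\sqrt{u_i\gamma_i(u)}\,(s,y)\,W_i(\mathrm ds,\mathrm dy).
\end{align*}
\end{definition}

The next assumption concerns only types without spontaneous branching. It says that such a type is catalyzed by every type on which it acts.

\begin{assumption}[Reciprocity]\label{ass:rec}
Let $i\ne j$ and $c_{j0}=0$. If $c_{ij}>0$ or $q_{ij}\not\equiv0$, then $c_{ji}>0$.
\end{assumption}

Define
\[
\cO=\{r\in\R_+^K:\ r_j+\gamma_j(r)>0\text{ for all }j\},\qquad
\zeta=\inf\{t:\ u(t,x)\notin\cO\text{ for some }x\}.
\]
Thus $\zeta$ is the first time at which a type and its branching rate vanish at the same point. Before $\zeta$, either one may vanish. Let $\mathscr S$ be the set of maps $I\to\cO$ that are H\"older continuous of some positive order.

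\begin{theorem}[Uniqueness up to $\zeta$]\label{thm:local}
Under Assumptions~\ref{ass:coef} and~\ref{ass:rec}, let $u_0\in\mathscr S$. The law of $(u(t))_{t<\zeta}$ is the same for all weak solutions of \eqref{eq:spde} starting from $u_0$.
\end{theorem}

\begin{theorem}[Well-posedness in law]\label{thm:main}
Let Assumption~\ref{ass:coef} hold, and let $u_0:I\to\R_+^K$ be H\"older continuous. Suppose that one of the following holds:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $K\ge2$, $c_{i0}=0$ for all $i$, $c_{ij}>0$ for all $1\le i\ne j\le K$, and $\sum_iu_{i,0}>0$ on $I$;
\item $c_{i0}>0$ for all $i$.
\end{enumerate}
Then \eqref{eq:spde} has a weak solution starting from $u_0$, and its law on $C([0,\infty);C(I;\R_+^K))$ is unique. The solutions form a strong Markov process on $\mathscr S$.
\end{theorem}

Case (a) contains the Dawson--Perkins model with arbitrary, possibly asymmetric and space-dependent, mutation and immigration. Case (b) contains the cyclic rates $\gamma_i(u)=c_{i0}+c_{i,i+1}u_{i+1}$ for every $K\ge2$.

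\section{Branching particle approximations}\label{sec:approx}

From now on Assumptions~\ref{ass:coef} and~\ref{ass:rec} are in force. Fix $T>0$, $\delta\in(0,1)$, $\alpha\in(0,1/4]$, and nonnegative $\varphi_1,\ldots,\varphi_K\in C(I)$. The approximation index $n$ is always large, and we put
\begin{equation}\label{eq:param}
\eps=\frac\alpha{10},\qquad\kappa=\frac\alpha{20},\qquad N=n^2,\qquad H=n^{\eps\kappa},\qquad\eta=H^{-2/\alpha}=n^{-\eps/10}.
\end{equation}
Constants may depend on all fixed quantities, but not on $n$. A quantity is \emph{negligible} if it is $O(n^{-k})$ for every $k$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability.

Divide $I$ into $n$ equal cells and let $\Lambda_n$ be the set of their midpoints. Functions on $\Lambda_n$ are identified with step functions, but their H\"older seminorms are computed on $\Lambda_n$. Let $\pi_n$ denote averaging over cells, and put $q^n_{ij}=\pi_nq_{ij}$, $\theta^n_i=\pi_n\theta_i$ and $b^n_i(r)=\sum_jq^n_{ij}r_j+\theta^n_i$. Let
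\[
\Delta_ng(x)=n^2\sum_{x'\sim x}\bigl(g(x')-g(x)\bigr),\qquad P^n_t=e^{t\Delta_n/2},
\]
where the sum is over the neighbors of $x$ in $\Lambda_n$. The kernel of $P^n_t$ with respect to Lebesgue measure is
\begin{equation}\label{eq:spectral}
p^n_t(x,y)=1+2\sum_{k=1}^{n-1}e^{-\nu_k^nt}\cos(k\pi x)\cos(k\pi y),\qquad \nu_k^n=n^2\Bigl(1-\cos\frac{k\pi}n\Bigr)\ge2k^2,
\end{equation}
for $x,y\in\Lambda_n$. Set $p^n_t=0$ for $t<0$. Summing the series gives, for $t,t'\le T$ in the second bound,
\begin{equation}\label{eq:kernel}
\begin{gathered}
p^n_t\le C\min(n,1+t^{-1/2}),\\
\int_0^T\|p^n_{t-s}(x,\cdot)-p^n_{t'-s}(x',\cdot)\|_2^2\dd s\le C\bigl(|x-x'|+|t-t'|^{1/2}\bigr).
\end{gathered}
\end{equation}
The associated random walk is the image of a free walk of variance $t$ under a $1$-Lipschitz folding map. Hence
\begin{equation}\label{eq:holder-heat}
[P^n_tg]_\alpha\le[g]_\alpha,\qquad\int_Ip^n_t(x,y)|x-y|^\alpha\dd y\le t^{\alpha/2},
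\end{equation}
where $y$ stands for the midpoint of its cell.

We now define the particle system. A state is a map $z:\Lambda_n\to(n^{-1}\mathbb N_0)^K$, and $nz_j(y)$ is the number of particles of type $j$ at $y$. Each particle therefore has mass $1/N$. A particle of type $j$ at $y$
\begin{itemize}[nosep]
\item jumps to each neighboring site at rate $n^2/2$;
\item splits at rate $\frac N2\gamma_j(z(y))+q^n_{jj}(y)^+$, and dies at rate $\frac N2\gamma_j(z(y))+q^n_{jj}(y)^-$;
\item produces a particle of type $i\ne j$ at $y$ at rate $q^n_{ij}(y)$.
\end{itemize}
Particles of type $i$ immigrate at $y$ at rate $n\theta^n_i(y)$. The drift of the total mass grows at most linearly, so the chain does not explode. Let $\cL$ be its generator.

A \emph{direction} is a pair $p=(i,y)$. Let $e_p$ be the state consisting of one particle of type $i$ at $y$, and put
\[
D_pg(z)=N\bigl(g(z+e_p)-g(z)\bigr).
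\]
We write $D^m$ for any product of $m$ such operators. The parts of $\cL g(z)$ due to the rates $\frac N2\gamma_i$ and to mutation are, respectively,
\begin{equation}\label{eq:gen}
\frac12\sum_i\int_I\gamma_i(z(y))\,z_i(y)\,D^2_{(i,y)}g(z-e_{(i,y)})\dd y,
\qquad
\sum_{i\ne j}\int_Iq^n_{ij}(y)z_j(y)\,D_{(i,y)}g(z)\dd y.
\end{equation}
Here and below, a term is zero when its coefficient is zero.

\begin{lemma}[H\"older estimate]\label{lem:holder}
Let $h$ be a pure jump process with values in $\R^{\Lambda_n}$ and $[h(0)]_\alpha\le C_0H$, and let $\tau\le T$ be a stopping time. Suppose that, before $\tau$, the drift of $h$ is $\frac12\Delta_nh+\beta$ with $|\beta|\le C_0$. Suppose also that each jump changes $h$ by at most $1/n$ at one or two sites, and that jumps affecting a given site have rate at most $C_0n^3$. Then, w.o.p.,
\begin{equation}\label{eq:holder}
|h(s,x)-h(s',x')|\le CH\bigl(|x-x'|+|s-s'|^{1/2}+n^{-1}\bigr)^\alpha\qquad\text{for all }s,s'\le\tau,\ x,x'\in\Lambda_n.
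\end{equation}
The constants depend only on $C_0$, $T$ and $\alpha$.
\end{lemma}

\begin{proof}
Let $M$ be the martingale part of $h$, stopped at $\tau$. For $s\le\tau$ we have $h(s)=P^n_sh(0)+\mathcal N(s)$, where
\[
\mathcal N(s)=\int_0^sP^n_{s-r}\bigl(\one_{\{r\le\tau\}}\beta\dd r+\mathrm dM_r\bigr).
\]
The first term satisfies \eqref{eq:holder} by \eqref{eq:holder-heat}. The martingale $\ip Mg$ has jumps at most $2n^{-2}\|g\|_\infty$, and its predictable bracket grows at rate at most $C\|g\|_2^2$. By \eqref{eq:kernel} and the Burkholder--Rosenthal inequality, for every $k\ge2$,
\[
\|\mathcal N(s,x)-\mathcal N(s',x')\|_{L^k(\Prob)}\le C_k\bigl(|x-x'|+|s-s'|^{1/2}+n^{-1}\bigr)^{1/2}.
\]
Since $H$ is a positive power of $n$, Markov's inequality and a union bound give \eqref{eq:holder} w.o.p.\ for times in $n^{-4}\mathbb N_0$. The total jump rate is at most $C_0n^4$. So, w.o.p., there are at most $H$ jumps between any two consecutive such times, and they change $h$ by at most $H/n$.
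\end{proof}

We localize by a smooth killing rate, which leaves the polynomial jump rates untouched. Define the compact sets
\[
\cO_\delta=\{r\in\R_+^K:\ r_j\le1/\delta\text{ and }r_j+\gamma_j(r)\ge\delta\text{ for all }j\}.
\]
If $\delta'<\delta$, then $\cO_\delta$ has positive distance from $\R_+^K\setminus\cO_{\delta'}$. Choose a smooth $\chi:\R^K\to[0,1]$, with bounded derivatives, equal to $0$ on $\cO_\delta$ and to $1$ on $\R_+^K\setminus\cO_{\delta/2}$. Put
\[
V(z)=\eta^{-4}\int_I\chi\bigl(P^n_{\eta^2}z(y)\bigr)\dd y,\qquad F(z)=\exp\Bigl(-\sum_i\ip{z_i}{\varphi_i}\Bigr),
\]
and
\begin{equation}\label{eq:f}
f(t,z)=\E_z\Bigl[F(z(t))\exp\Bigl(-V(z(t))-\int_0^tV(z(s))\dd s\Bigr)\Bigr].
\end{equation}
Then $0\le f\le1$ and $\partial_tf=\cL f-Vf$. Since $P^n_{\eta^2}e_p\le C/(N\eta)$, for $m\ge1$ and all states we have
\begin{equation}\label{eq:crude}
|D^mV|+|D^mf(0,\cdot)|\le C_m\eta^{-5m},\qquad|D^mf(t,\cdot)|\le(2N)^m.
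\end{equation}
For $L\ge1$, let $\cZ_L$ be the set of states with $[z_j]_\alpha\le LH$ and $\|z_j\|_\infty\le L$ for all $j$.

\begin{lemma}[Localization]\label{lem:kill}
For fixed $L$, the value $f(t,z)$ is negligible, uniformly over $t\le T$ and over $z\in\cZ_L$ that take a value outside $\cO_{\delta/3}$.
\end{lemma}

\begin{proof}
Let $z(x)\notin\cO_{\delta/3}$. Apply Lemma~\ref{lem:holder} until time $t\wedge\eta^2$ or until some density exceeds $L+1$. Since $H\eta^\alpha=1/H$, w.o.p.\ the latter does not happen, and
\[
|P^n_{\eta^2}z(s,y)-z(0,x)|\le C/H\qquad\text{for }s\le t\wedge\eta^2,\ |y-x|\le\eta.
\]
Hence $V(z(s))\ge c\eta^{-3}$ for these $s$. Whether $t\le\eta^2$ or $t>\eta^2$, the exponential in \eqref{eq:f} is then at most $e^{-c/\eta}$.
\end{proof}

\section{A coupling with accelerated branching}\label{sec:coupling}

Fix $\ell\in[\eps,2)$ and put
\[
\lambda=n^\ell,\qquad\rho=\lambda^{-\kappa},\qquad t_0=\lambda^{-1/2}.
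\]
By \eqref{eq:param},
\begin{equation}\label{eq:scales}
H\le\rho^{-1},\qquad\eta^{-5}\le\lambda<N,\qquad t_0^{\alpha/2}=\rho^5,\qquad n^{-1}\le t_0^{1/2}\le\rho^5.
\end{equation}
Fix also $m\ge1$ and $L\ge1$, and write $[m]=\{1,\ldots,m\}$. Take $t\le T$, a state $z(0)\in\cZ_L$, and directions $p_l=(j_l,y_l^0)$ for $l\in[m]$. All estimates below are uniform in $t$, $z(0)$ and the directions.

We construct a chain $X=(z,w_1,\ldots,w_m)$. The \emph{base} $z$ is a state. The \emph{cluster} $w_l$ consists of particles of type $j_l$ and starts from $e_{p_l}$. We also write $w_l$ for its density, and $|w_l|=\ip{w_l}1$ for its mass. The chain is frozen at the minimum $\tau$ of $t$ and the first time at which one of the following occurs:
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item $|w_l|\ge1/\lambda$ for some $l$;
\item $z$ takes a value outside $\cO_{\delta/4}$;
\item $\|w_l\|_\infty>\rho^3/m$ for some $l$.
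\end{enumerate}
Before $\tau$, all particles walk, and split or die at the rates $(q^n_{jj})^\pm$, as in Section~\ref{sec:approx}. Mutation and immigration act on the base only. To define the remaining moves at a site $y$ for type $j$, put
\[
\Gamma=\frac N2\gamma_j(z(y)),\qquad B=B_j(y)=\rho^{-1}\one_{\{z_j(y)\ge\rho^2\}},\qquad\xi=nz_j(y),\qquad\omega_l=nw_l(y).
\]
With $l$ ranging over the clusters of type $j$, the moves are as follows:
\begin{itemize}[nosep]
\item the base gains or loses a particle, each at rate $\Gamma\,(\xi-B\sum_l\omega_l)$;
\item cluster $l$ gains or loses a particle, each at rate $\Gamma(1+B)\omega_l$;
\item a particle passes from the base to cluster $l$, or from cluster $l$ to the base, each at rate $\Gamma B\omega_l$.
\end{itemize}
The first rate is nonnegative because (iii) has not occurred. Let $\cL^\circ$ be the generator of $X$.

For $J\subset[m]$, put $w_J=\sum_{l\in J}w_l$ and
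\[
\nabla_Jg(z)=\sum_{J'\subset J}(-1)^{|J\setminus J'|}g(z+w_{J'}).
\]
Let $\cD(s,X)=\nabla_{[m]}f(s,z)$, so that
\begin{equation}\label{eq:start}
D_{p_1}\cdots D_{p_m}f(t,z(0))=N^m\cD(t,X(0)).
\end{equation}

\begin{lemma}[Equation for the mixed difference]\label{lem:equation}
At every state where the chain is not frozen,
\[
\partial_s\cD=\cL^\circ\cD-V(z)\cD+\cS_1+\cS_2+\cS_3+\cS_4,
\]
where
\begin{align*}
\cS_1&=\frac12\sum_l\sum_{i\ne j_l}c_{ij_l}\int_Iw_l(y)z_i(y)\,\nabla_{[m]\setminus\{l\}}D^2_{(i,y)}f(z+w_l-e_{(i,y)})\dd y,\\
\cS_2&=\frac12\sum_{l\ne l'}c_{j_{l'}j_l}\int_Iw_l(y)w_{l'}(y)\,\nabla_{[m]\setminus\{l,l'\}}D^2_{(j_{l'},y)}f(z+w_l+w_{l'}-e_{(j_{l'},y)})\dd y,\\
\cS_3&=\sum_l\sum_{i\ne j_l}\int_Iw_l(y)q^n_{ij_l}(y)\,\nabla_{[m]\setminus\{l\}}D_{(i,y)}f(z+w_l)\dd y,\\
\cS_4&=-\sum_{\emptyset\ne J\subset[m]}\nabla_JV(z)\,\nabla_{[m]\setminus J}f(z+w_J).
\end{align*}
\end{lemma}

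\begin{proof}
Fix $J$, and consider type $j$ at $y$. An exchange with cluster $l$ changes $z+w_J$ only if $l\notin J$. The three moves therefore add a particle to $z+w_J$ at rate
\[
\Gamma\Bigl(\xi-B\sum_l\omega_l+(1+B)\sum_{l\in J}\omega_l+B\sum_{l\notin J}\omega_l\Bigr)=\Gamma\Bigl(\xi+\sum_{l\in J}\omega_l\Bigr),
\]
and they remove one at the same rate. In particular, $B$ cancels. Thus $z+w_J$ evolves according to $\cL$, except that the clusters neither catalyze nor mutate. By \eqref{eq:gen}, with $z'=z+w_J$,
\begin{align*}
&(\cL f)(z')-\cL^\circ[f(z+w_J)]\\
&\qquad=\sum_{l\in J}\sum_{i\ne j_l}\int_Iw_l(y)\Bigl[\frac{c_{ij_l}}2z_i'(y)D^2_{(i,y)}f(z'-e_{(i,y)})+q^n_{ij_l}(y)D_{(i,y)}f(z')\Bigr]\dd y.
\end{align*}
Take the alternating sum over $J$ of the equation $\partial_sf=\cL f-Vf$. Then apply the product rule
\[
\nabla_J(gh)(z)=\sum_{J'\subset J}\nabla_{J'}g(z)\,\nabla_{J\setminus J'}h(z+w_{J'})
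\]
to $Vf$ and to the terms containing the affine factor $z_i'(y)$.
\end{proof}

Before $\tau$ we have $Bw_l\le1$. So Lemma~\ref{lem:holder} applies to each component of the base and to each cluster. Let $\cG_0$ be the event that \eqref{eq:holder} holds for all of them; it holds w.o.p. A nonnegative function with maximum $a\le1$ and H\"older seminorm at most $CH$ has integral at least $ca(a/H)^{1/\alpha}$. Since $|w_l|\le2/\lambda$ up to time $\tau$, on $\cG_0$ we obtain
\begin{equation}\label{eq:wsmall}
\|w_l\|_\infty\le CH\lambda^{-\alpha/(1+\alpha)}\le C\rho^{15}.
\end{equation}
Hence (iii) does not occur on $\cG_0$.

Next we size-bias the clusters. Under a new law $\Prob^*$, one particle of each cluster is marked, and $Y_l$ denotes its position. Regard each rate proportional to $\omega_l$ that changes cluster $l$ as a sum over the particles of that cluster. For the marked particle, the rates of the moves that enlarge the cluster are doubled, and the rates of the moves that shrink it are set to zero. All other rates are unchanged. Until $\tau$, the $Y_l$ are independent random walks with generator $\frac12\Delta_n$. Write $\mathbf Y=(Y_1,\ldots,Y_m)$.

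\begin{lemma}[Size-biasing]\label{lem:spine}
Let $s\le t$, and let $\Xi(X,\mathbf y)\ge0$ depend on $\mathbf y\in\Lambda_n^m$ and on the path of $X$ up to time $s$. Then
\begin{equation}\label{eq:spine}
N^m\,\E\int_{I^m}\Xi(X,\mathbf y)\prod_lw_l(s,y_l)\dd\mathbf y=\E^*\bigl[\mathcal E_s\,\Xi(X,\mathbf Y(s))\bigr],
\end{equation}
where $\mathcal E_s=\exp\int_0^{s\wedge\tau}\sum_lq^n_{j_lj_l}(Y_l)\dd r$. In particular, $\cG_0$ holds w.o.p.\ under $\Prob^*$.
\end{lemma}

\begin{proof}
Put $\Pi g(X)=\sum_{\mathbf y}\prod_l\omega_l(y_l)\,g(X,\mathbf y)$. A move that enlarges cluster $l$ at $y$ adds one to the weight $\omega_l(y)$, and a move that shrinks it subtracts one. These corrections produce the modified rates of the marked particle. They also produce a potential equal to the difference between the two rates per particle, which is $q^n_{j_lj_l}$. Thus, if $\cL^*$ is the generator under $\Prob^*$,
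\[
\cL^\circ\Pi g=\Pi\Bigl(\cL^*+\sum_lq^n_{j_lj_l}(y_l)\Bigr)g
\]
at states that are not frozen. Only finitely many states are reachable, so $\Pi$ also intertwines the corresponding semigroups. It commutes with multiplication by functions of $X$, and \eqref{eq:spine} follows by iteration over finitely many times. The last assertion holds because $\mathcal E_s$ is bounded below and $N^m\prod_l|w_l|\le(2N)^m$.
\end{proof}

We abbreviate $z_i(s,Y_l(s))$ to $z_i(Y_l)$, and similarly $\gamma_j(Y_l)$ and $B_j(Y_l)$. Under $\Prob^*$, the drift of $|w_l|$ is $\bigl((1+2B_{j_l})\gamma_{j_l}\bigr)(Y_l)+O(|w_l|)$. Since $0\le|w_l|\le2/\lambda$, for every stopping time $\sigma\le\tau$ we have
\begin{equation}\label{eq:clock}
\E^*\Bigl[\int_\sigma^\tau\bigl((1+2B_{j_l})\gamma_{j_l}\bigr)(Y_l)\dd s\Bigm|\cF_\sigma\Bigr]\le\frac C\lambda.
\end{equation}
Here $\cF_\sigma$ refers to the filtration of the marked chain.

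\begin{lemma}[The base along a marked path]\label{lem:path}
There is an event $\cG\subset\cG_0$, holding w.o.p.\ under $\Prob^*$, on which the following are true for every $l$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $t_0\le s\le\tau$, then $\gamma_{j_l}(Y_l)\le C\rho^3$ and $z_{j_l}(Y_l)\ge\delta/5$ at time $s$.
\item If $z_{j_l}(0,y_l^0)\ge\rho/L$, then $z_{j_l}(Y_l)\ge\rho/(2L)$ throughout $[0,\tau]$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:clock} and Markov's inequality, applied successively,
\[
\Prob^*\Bigl(\int_0^\tau\gamma_{j_l}(Y_l)\dd s>2kC/\lambda\Bigr)\le2^{-k},\qquad k\ge1.
\]
So this integral is at most $H/\lambda$ w.o.p. Also, w.o.p., no $Y_l$ moves by more than $Ht_0^{1/2}$ within a time interval of length $t_0$. Let $\cG$ be the intersection of these events with $\cG_0$. By \eqref{eq:holder} and \eqref{eq:scales}, on $\cG$ the oscillation of $z(Y_l)$ over any interval of length $t_0$ is at most $CH^2t_0^{\alpha/2}\le C\rho^3$.

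Let $t_0\le s\le\tau$. At some time in $[s-t_0,s]$ we have $\gamma_{j_l}(Y_l)\le H/(\lambda t_0)\le\rho^3$. This gives the first bound in (a). The second follows because $z$ is $\cO_{\delta/4}$-valued before $\tau$. Assertion (b) follows from the oscillation bound for $s\le t_0$, and from (a) for $s\ge t_0$.
\end{proof}

The next lemma estimates the coefficients of $\cS_1$, $\cS_2$ and $\cS_3$.

\begin{lemma}[Occupation estimates]\label{lem:occupation}
Let $j=j_l$ and $i\ne j$. Then
\begin{align}
c_{ij}\,\E^*\int_0^\tau z_i(Y_l)\dd s&\le C/\lambda,\label{eq:E1}\\
c_{ij}\,\E^*\int_0^\tau z_i(Y_l)\,\one_{\{z_i(Y_l)<\rho\ \mathrm{or}\ z_j(Y_l)\ge\rho^2\}}\dd s&\le C\rho/\lambda,\label{eq:E2}\\
c_{ij}\,\E^*\int_0^\tau n\one_{\{Y_l=Y_{l'}\}}\dd s&\le C\rho\qquad\text{if }j_{l'}=i,\label{eq:E3}\\
\E^*\int_0^\tau q^n_{ij}(Y_l)\dd s&\le C\rho.\label{eq:E4}
\end{align}
\end{lemma}

\begin{proof}
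\emph{Step 1: catalysis.}
Assumption~\ref{ass:rec} gives $c_{ij}r_i\le C\gamma_j(r)$ on $\cO_{\delta/4}$. So \eqref{eq:E1} follows from \eqref{eq:clock}. Where $z_j\ge\rho^2$, we have $c_{ij}z_i\le C\rho B_j\gamma_j$. Where $z_j<\rho^2$ and $z_i<\rho$, we have $\gamma_j\ge\delta/5$, and hence $z_i\le C\rho\gamma_j$. So \eqref{eq:E2} also follows from \eqref{eq:clock}.

\emph{Step 2: collisions.}
Assume $c_{ij}>0$. On $\cG$, a collision $Y_l=Y_{l'}$ at a time in $[t_0,\tau]$ would give
\[
\gamma_i(Y_{l'})\ge c_{ij}z_j(Y_l)\ge c_{ij}\delta/5,
\]
contrary to Lemma~\ref{lem:path}(a) for $l'$. By independence of the walks and \eqref{eq:kernel}, the times before $t_0$ contribute at most $Ct_0^{1/2}$. This proves \eqref{eq:E3}.

\emph{Step 3: mutation.}
Write $q=q^n_{ij}$. The times before $t_0$ contribute at most $Ct_0$. If $c_{j0}>0$, then $\tau<t_0$ on $\cG$ by Lemma~\ref{lem:path}(a), and we are done. Otherwise we may assume $q_{ij}\not\equiv0$. Then $c_{ji}>0$, so $z_i\le C\gamma_j$. The idea is that a long exposure to mutation would build up the catalyst $z_i$ near $Y_l$.

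Let $R=(\mathrm{Id}-t_0\Delta_n)^{-1}$. By \eqref{eq:kernel} and \eqref{eq:holder-heat}, this is a Markov operator whose kernel is at most $Ct_0^{-1/2}$ and has $\alpha$th moment at most $C\rho^5$. Under $\Prob^*$, the drift of $z_i$ is $\frac12\Delta_nz_i+b_i^n(z)$, minus a loss of mass at rate $(B_i\gamma_i)(Y_{l'})$ at each $Y_{l'}$ with $j_{l'}=i$. The walk $Y_l$ contributes a second $\frac12\Delta_n$ to the drift of $Rz_i(Y_l)$. Since $\Delta_nR=(R-\mathrm{Id})/t_0$ and $b^n_i(z)\ge qz_j-Cz_i$, that drift is at least
\[
R(qz_j)(Y_l)+(t_0^{-1}-C)Rz_i(Y_l)-t_0^{-1}z_i(Y_l)-Ct_0^{-1/2}\sum_{l'}(B_{j_{l'}}\gamma_{j_{l'}})(Y_{l'}).
\]
The second term is nonnegative. On $\cG$, at times in $[t_0,\tau]$, Lemma~\ref{lem:path}(a) and \eqref{eq:holder} give
\[
R(qz_j)(Y_l)\ge\frac\delta5Rq(Y_l)-C\rho^4,\qquad Rz_i(Y_l)\le C\rho^3.
\]
Apply Dynkin's formula between $t_0\wedge\tau$ and $\tau$, and use \eqref{eq:clock}. We obtain
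\[
\E^*\int_{t_0\wedge\tau}^\tau Rq(Y_l)\dd s\le C\Bigl(\rho^3+\frac1{\lambda t_0}\Bigr)\le C\rho^3.
\]
Finally, $Rq-q=t_0\Delta_nRq$. Dynkin's formula for the bounded process $Rq(Y_l)$ therefore gives $|\E^*\int_0^\tau(Rq-q)(Y_l)\dd s|\le Ct_0$. This proves \eqref{eq:E4}.
\end{proof}

\section{Derivative estimates of all orders}\label{sec:derivatives}

Call a direction $(j,y)$ \emph{$L$-low} at $z$ if $z_j(y)<\rho/L$. For $m,r\ge0$, let
\[
a_{m,r}(L)=\sup|D_{p_1}\cdots D_{p_m}f(t,z)|,
\]
where the supremum is over $t\le T$, $z\in\cZ_L$, and lists $p_1,\ldots,p_m$ of which at most $r$ entries are $L$-low at $z$. Put $a_{m,-1}=0$. These quantities increase with $r$ and $L$. Moreover, $a_{0,r}\le1$, and $a_{m,m}$ does not depend on $\ell$.

\begin{proposition}[Recursive inequality]\label{prop:recursion}
For $\ell\in[\eps,2)$, $m\ge1$, $r\ge0$ and $L\ge1$, there are constants $C$ and $L'$ such that, for large $n$,
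\begin{equation}\label{eq:recursion}
a_{m,r}(L)\le C\Bigl(\lambda^m+\sum_{k=1}^m\lambda^ka_{m-k,r}+\frac1\lambda a_{m+1,r-1}+\rho\,a_{m,r+2}+\frac\rho\lambda a_{m+1,r+2}\Bigr),
\end{equation}
where all terms on the right are evaluated at $L'$.
\end{proposition}

\begin{proof}
Run the coupling from data admissible for $a_{m,r}(L)$. By \eqref{eq:start}, Lemma~\ref{lem:equation}, Dynkin's formula and $V\ge0$,
\begin{equation}\label{eq:dynkin}
|D_{p_1}\cdots D_{p_m}f(t,z(0))|\le N^m\E|\cD(t-\tau,X(\tau))|+\sum_{k=1}^4N^m\E\int_0^\tau|\cS_k(t-s,X(s))|\dd s.
\end{equation}

\emph{Step 1: from clusters to single particles.}
List the particles of $w_l$ in increasing order of the number $k/\omega_l(y)$ assigned to the $k$th particle at $y$. Every partial sum is then within $1/n$, at each site, of $\vartheta w_l$ for some $\vartheta\in[0,1]$. Adding the particles one at a time gives
\begin{equation}\label{eq:telescope}
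|\nabla_Jg(z')|\le\int_{I^J}\max_{z''}\Bigl|\prod_{l\in J}D_{(j_l,y_l)}g(z'')\Bigr|\prod_{l\in J}w_l(y_l)\dd y_l,
\end{equation}
where $z''$ ranges over $z'$ plus such partial sums.

Apply this to the terms of \eqref{eq:dynkin}. By \eqref{eq:spine}, the integrals against $N^m\prod_lw_l(y_l)$ become $\Prob^*$-expectations with $y_l=Y_l$, up to the bounded factor $\mathcal E_s$. On $\cG_0$, all states $z''$ that arise lie in $\cZ_{L'}$ for a constant $L'\ge3L$, and they satisfy $z''\ge z-1/n$. By Lemma~\ref{lem:path}(b), on $\cG$ the direction $(j_l,Y_l)$ can be $L'$-low at $z''$ only if $p_l$ was $L$-low at $z(0)$. The complements of $\cG_0$ and $\cG$ make a negligible contribution, by \eqref{eq:crude}. Negligible terms are absorbed in $\lambda^m$.

\emph{Step 2: the terminal term.}
If $\tau=t$, then \eqref{eq:crude} and \eqref{eq:scales} give $|\cD|\le C\lambda^m\prod_l|w_l|$, which contributes $C\lambda^m$. If (i) occurs for cluster $l$, then
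\[
|\cD|\le\lambda|w_l|\Bigl(|\nabla_{[m]\setminus\{l\}}f(z+w_l)|+|\nabla_{[m]\setminus\{l\}}f(z)|\Bigr),
\]
which contributes $C\lambda a_{m-1,r}$. If (ii) occurs, then by \eqref{eq:wsmall} every $z+w_J$ takes a value outside $\cO_{\delta/3}$ on $\cG_0$. So $\cD$ is negligible by Lemma~\ref{lem:kill}. Case (iii) does not occur on $\cG_0$.

\emph{Step 3: the term $\cS_1$.}
For given $l$ and $i$, its contribution is at most
\[
Cc_{ij_l}\,\E^*\int_0^\tau z_i(Y_l)\max_{z''}\Bigl|D^2_{(i,Y_l)}\prod_{l'\ne l}D_{(j_{l'},Y_{l'})}f(t-s,z'')\Bigr|\dd s.
\]
On $\cG$ the maximum is at most $a_{m+1,r+2}$. By \eqref{eq:E2}, the times at which $z_i(Y_l)<\rho$ or $z_{j_l}(Y_l)\ge\rho^2$ contribute at most $C\rho\lambda^{-1}a_{m+1,r+2}$.

At the remaining times, $z_i(Y_l)\ge\rho$ and $z_{j_l}(Y_l)<\rho^2$. The first inequality shows that the direction $(i,Y_l)$ is not $L'$-low. The second shows, by Lemma~\ref{lem:path}(b), that $p_l$ was one of the $L$-low directions. So at most $r-1$ of the $m+1$ directions are $L'$-low, and for $r=0$ there are no such times. By \eqref{eq:E1}, these times contribute at most $C\lambda^{-1}a_{m+1,r-1}$.

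\emph{Step 4: the other terms.}
The terms $\cS_2$ and $\cS_3$ contain differences of order $m$ with at most $r+2$ low directions. For $\cS_2$, note that
\[
\int_Iw_l(y)w_{l'}(y)g(y)\dd y=\int_{I^2}n\one_{\{y_l=y_{l'}\}}\,g(y_l)\,w_l(y_l)w_{l'}(y_{l'})\dd y_l\dd y_{l'},
\]
where the indicator compares cells. By \eqref{eq:E3} and \eqref{eq:E4}, these two terms contribute at most $C\rho\,a_{m,r+2}$. Finally, $|\nabla_JV|\le C\lambda^{|J|}\prod_{l\in J}|w_l|$ by \eqref{eq:crude}. Hence $\cS_4$ contributes at most $C\sum_{k=1}^m\lambda^ka_{m-k,r}$.
\end{proof}

The term $\lambda^{-1}a_{m+1,r-1}$ in \eqref{eq:recursion} has no small factor, but it uses up a low direction. This is enough for the following bound.

\begin{proposition}[Growth of the differences]\label{prop:derivatives}
For all $m\ge0$ and $L\ge1$,
\[
\sup_{t\le T}\ \sup_{z\in\cZ_L}\ \max_{p_1,\ldots,p_m}|D_{p_1}\cdots D_{p_m}f(t,z)|\le n^{m\eps+o(1)}.
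\]
\end{proposition}

\begin{proof}
Define
\[
\beta(m)=\sup_L\,\limsup_{n\to\infty}\frac{\log a_{m,m}(L)}{\log n},\qquad\ell^*=\limsup_{m\to\infty}\frac{\beta(m)}m.
\]
By \eqref{eq:crude}, $\beta(m)\le2m$ and $\ell^*\le2$. We claim that, for $\ell\in[\eps,2)$,
\begin{equation}\label{eq:claim}
\ell^*<(1+\kappa/5)\,\ell\quad\Longrightarrow\quad\beta(m)\le m\ell\ \text{ for all }m.
\end{equation}
For this $\ell$, put
\[
g(m,r)=\sup_L\,\limsup_{n\to\infty}\frac{\log a_{m,r}(L)}{\log n}-m\ell\ \le\ \beta(m)-m\ell.
\]
If $g(m,r)>0$, then $m\ge1$, and \eqref{eq:recursion} shows that at least one of the following holds:
\begin{enumerate}[label=\textup{(\arabic*)},nosep]
\item $g(m',r)\ge g(m,r)$ for some $m'<m$;
\item $r\ge1$ and $g(m+1,r-1)\ge g(m,r)$;
\item $g(m',r+2)\ge g(m,r)+\kappa\ell$ for some $m'\in\{m,m+1\}$.
\end{enumerate}
Suppose that $g(m_0,m_0)>0$ for some $m_0$. Following these alternatives gives an infinite sequence of pairs $(m,r)$ along which $g$ does not decrease. The positive integer $m+2r$ decreases in steps (1) and (2), and increases by at most $5$ in step (3). So step (3) occurs infinitely often. After its $k$th occurrence,
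\[
m\le3m_0+5k,\qquad\beta(m)-m\ell\ge k\kappa\ell.
\]
Since $\beta(m)\le2m$, these values of $m$ tend to infinity. It follows that $\ell^*\ge\ell+\kappa\ell/5$, which proves \eqref{eq:claim}.

If $\ell^*>\eps$, choose $\ell\in[\eps,\ell^*)$ with $(1+\kappa/5)\ell>\ell^*$. Then \eqref{eq:claim} gives $\ell^*\le\ell$, a contradiction. Hence $\ell^*\le\eps$, and \eqref{eq:claim} with $\ell=\eps$ finishes the proof.
\end{proof}

\begin{remark}
Reciprocity is used only in Lemma~\ref{lem:occupation}. In a one-directional cycle with $K\ge3$, the coefficient of $\cS_1$ for a cluster of type $j$ is $z_{j-1}$, whereas \eqref{eq:clock} controls $z_{j+1}$. This is why the proof does not cover that model without spontaneous branching.
\end{remark}

\section{Identification of the law}\label{sec:law}

We turn $f$ into a smooth test function. For $v:\Lambda_n\to\R_+^K$, let $Z$ be a random state whose particle numbers $nZ_i(y)$ are independent Poisson variables with means $nv_i(y)$. Put $\sT g(v)=\E g(Z)$ and
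\[
U(t,v)=\sT[f(t,\cdot)](v).
\]
For a direction $p=(i,y)$, write $v_p=v_i(y)$. The Poisson identities are
\begin{equation}\label{eq:poisson}
n\,\partial_{v_p}\sT g=\sT D_pg,\qquad\sT[z_p\,g(z-e_p)]=v_p\sT g,\qquad\sT[z_p\,g]=v_p\bigl(\sT g+N^{-1}\sT D_pg\bigr).
\end{equation}
Let $\partial_iU$ and $\partial_i^2U$ denote the functions $y\mapsto\sT D_{(i,y)}f$ and $y\mapsto\sT D^2_{(i,y)}f$. Call $v$ \emph{regular} if $0\le v_i\le5/\delta$ and $[v_i]_\alpha\le H$ for all $i$.

\begin{lemma}[Approximate backward equation]\label{lem:backward}
Uniformly over $t\le T$ and regular $v$, we have $|\partial_iU|+|\partial_i^2U|\le n^{2\eps+o(1)}$ and
\begin{equation}\label{eq:backward}
\partial_tU=\sum_i\Bigl\langle\frac12\Delta_nv_i+b_i^n(v),\partial_iU\Bigr\rangle+\frac12\sum_i\ip{v_i\gamma_i(v)}{\partial_i^2U}-V(v)U+o(1).
\end{equation}
\end{lemma}

\begin{proof}
For regular $v$ we have $\|Z-v\|_\infty\le n^{-1/3}$ w.o.p. Since $\alpha\le1/4$, it follows that $Z\in\cZ_L$ w.o.p.\ for a fixed $L$. Proposition~\ref{prop:derivatives} and \eqref{eq:crude} then give $|\sT D^mf|\le n^{m\eps+o(1)}$.

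Apply $\sT$ to $\partial_tf=\cL f-Vf$ and use \eqref{eq:poisson}. The terms for walking, death, immigration and spontaneous branching give the corresponding terms of \eqref{eq:backward} exactly. The terms for births at rates $(q^n_{ij})^+$ and for catalysis do so up to the errors $O(N^{-1}|\sT D^2f|)$ and $O(N^{-1}|\sT D^3f|)$, respectively. Finally,
\[
|\sT(Vf)-V(v)\sT f|\le C\eta^{-4}\,\E\int_I|Z-v|\dd y\le C\eta^{-4}n^{-1/2}.
\]
All three errors tend to zero.
\end{proof}

Now let $u$ be any weak solution whose initial state $u_0$ is $\alpha$-H\"older and $\cO_{2\delta}$-valued. Let $\sigma$ be the first time at which $u$ takes a value outside $\cO_{\delta/4}$. For $s\le\sigma\wedge T$, define the lattice process
\begin{equation}\label{eq:v}
\begin{aligned}
\mathrm dv_i(s,y)&=\Bigl(\frac12\Delta_nv_i+\pi_nb_i(\cdot,u)\Bigr)(s,y)\dd s+n\int_{C_y}\sqrt{u_i\gamma_i(u)}\,(s,x)\,W_i(\mathrm ds,\mathrm dx),\\
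v_i(0)&=\pi_nu_{i,0}+n^{-\alpha/4},
\end{aligned}
\end{equation}
where $C_y$ is the cell of $y$. This is a linear equation whose forcing is supplied by $u$.

\begin{lemma}[Lattice approximation]\label{lem:lattice}
With probability tending to one, for all $s\le\sigma\wedge T$ and all $i$,
\begin{equation}\label{eq:close}
\|v_i(s)-n^{-\alpha/4}-u_i(s)\|_\infty\le n^{-\alpha/4},\qquad[v_i(s)]_\alpha\le H.
\end{equation}
\end{lemma}

\begin{proof}
Compare \eqref{eq:spectral} with the cosine series of $p_s$, and use $|\nu_k^n-k^2\pi^2/2|\le Ck^4/n^2$. For $s\le T$ this gives
\[
\sup_{x,y\in I}|p^n_s(x,y)-p_s(x,y)|\le C\sum_{k\ge1}\frac kne^{-k^2s}\le\frac C{ns}.
\]
Both kernels have integral one and are bounded by $Cs^{-1/2}$. Consequently,
\begin{gather*}
\int_0^T\|p^n_s(x,\cdot)-p_s(x,\cdot)\|_2^2\dd s\le\frac{C\log n}n,\\
\|P^n_s\pi_nu_{i,0}-P_su_{i,0}\|_\infty\le C\min\Bigl(s^{\alpha/2}+n^{-\alpha},\frac1{ns}\Bigr)\le Cn^{-\alpha/3}.
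\end{gather*}
In the mild forms of $u_i$ and $v_i$, set the coefficients to zero after $\sigma$, so that they are bounded. Let $\mathcal N$ and $\mathcal N^n$ be the respective sums of the drift and stochastic convolutions. By the Burkholder--Davis--Gundy inequality,
\[
\|\mathcal N^n(s,x)-\mathcal N(s,x)\|_{L^k(\Prob)}\le C_kn^{-1/3}\qquad\text{for every }k.
\]
By \eqref{eq:kernel}, its continuum analogue and Kolmogorov's criterion, the H\"older norms of order $1/3$ in the parabolic metric are bounded in probability, for $\mathcal N$ on $[0,T]\times I$ and for $\mathcal N^n$ on $[0,T]\times\Lambda_n$. A union bound over $\Lambda_n$ and a time grid of mesh $n^{-2}$ now gives $\sup|\mathcal N^n-\mathcal N|\le n^{-1/4}$ with probability tending to one. Together with \eqref{eq:holder-heat}, this proves \eqref{eq:close}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Choose $\alpha\le1/4$ and $\delta$ so that $u_0$ is $\alpha$-H\"older and $\cO_{2\delta}$-valued.

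\emph{Step 1: It\^o's formula.}
Let $\sigma_n$ be the minimum of $\sigma\wedge T$ and the first time at which \eqref{eq:close} fails. Up to $\sigma_n$, the process $v$ is regular and $\|v_i-u_i\|_\infty\le2n^{-\alpha/4}$. Apply It\^o's formula to
\[
M_s=\exp\Bigl(-\int_0^sV(v(r))\dd r\Bigr)\,U(T-s,v(s)).
\]
By \eqref{eq:poisson}, \eqref{eq:backward} and \eqref{eq:v}, the absolute value of its drift is at most
\[
\sum_i\Bigl|\ip{\pi_nb_i(\cdot,u)-b_i^n(v)}{\partial_iU}+\frac12\ip{\pi_n(u_i\gamma_i(u))-v_i\gamma_i(v)}{\partial_i^2U}\Bigr|+o(1).
\]
This is at most $n^{-\alpha/4+2\eps+o(1)}+o(1)$, which tends to zero because $2\eps=\alpha/5$. Hence
\[
U(T,v(0))=\E M_{\sigma_n}+o(1).
\]

\emph{Step 2: one-dimensional distributions.}
Recall that $0\le M\le1$ and that $\sigma_n=\sigma\wedge T$ with probability tending to one. The following statements refer to this event. If $\sigma<T$, then the Poisson state associated with $v(\sigma)$ takes a value outside $\cO_{\delta/3}$ w.o.p., so $M_\sigma$ is negligible by Lemma~\ref{lem:kill}. If $\sigma\ge T$, then $T<\zeta$ and $M_T\le F(u(T))+o(1)$.

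Let $\Omega_\delta$ be the event that $u$ is $\cO_{2\delta}$-valued on $[0,T]$. On $\Omega_\delta$, the field $P^n_{\eta^2}v$ is $\cO_\delta$-valued, so $V(v)=0$ on $[0,T]$. Likewise $V(Z)=0$ w.o.p.\ at time $T$. Thus $M_T=F(u(T))+o(1)$ on $\Omega_\delta$. We conclude that
\begin{equation}\label{eq:sandwich}
\E[F(u(T));\Omega_\delta]\le\liminf_{n\to\infty}U(T,v(0))\le\limsup_{n\to\infty}U(T,v(0))\le\E[F(u(T));T<\zeta].
\end{equation}
The two middle terms depend on $\delta$ and are Borel functions of $u_0$, but they do not depend on the solution. As $\delta\downarrow0$, the events $\Omega_\delta$ increase to $\{T<\zeta\}$. So $\E[F(u(T));T<\zeta]$ is the same for all solutions. Laplace functionals determine finite measures on $C(I;\R_+^K)$. Hence the law of $u(T)$ on $\{T<\zeta\}$ is a sub-probability kernel $\mathsf P_T(u_0,\cdot)$ that does not depend on the solution.

\emph{Step 3: the law of the path.}
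Let $s$ be a finite stopping time. By the mild equation and Kolmogorov's criterion, $u(s)$ is $\alpha$-H\"older. On $\{s<\zeta\}$ it therefore lies in $\mathscr S$. The shifted process solves \eqref{eq:spde} with the shifted noises, which are independent of $\cF_s$. Applying Steps 1 and 2 conditionally on $\cF_s$ gives
\begin{equation}\label{eq:markov}
\Prob\bigl(u(s+T)\in\cdot\,,\ s+T<\zeta\bigm|\cF_s\bigr)=\mathsf P_T(u(s),\cdot)\qquad\text{on }\{s<\zeta\}.
\end{equation}
Iterating over deterministic times determines all finite-dimensional distributions of $(u(t))_{t<\zeta}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Existence is Proposition~\ref{prop:existence}. Assumption~\ref{ass:rec} holds in both cases. In case (b) we have $\cO=\R_+^K$, so $\zeta=\infty$. In case (a) we have $\cO=\R_+^K\setminus\{0\}$, and $\zeta=\infty$ almost surely by Proposition~\ref{prop:positive}. Uniqueness in law now follows from Theorem~\ref{thm:local}, and the strong Markov property from \eqref{eq:markov}.
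\end{proof}

\appendix

\section{Existence and strict positivity}

The arguments in this appendix are standard; see \cite{Mueller,Shiga}. We include them for the present boundary condition and coefficients.

\begin{lemma}[Linear equations]\label{lem:linear}
Let $\beta$ and $\varsigma$ be bounded predictable fields, and let $\Theta\ge0$ be a predictable field with bounded second moments on finite time intervals. Then the continuous mild solution of
\[
\partial_t\Psi=\frac12\Delta_N\Psi+\beta\Psi+\Theta+\varsigma\Psi\dot W
\]
with a continuous initial state $\Psi(0)\ge0$ is nonnegative.
\end{lemma}

\begin{proof}
By localization we may assume that $\Psi(0)$ is bounded. Let $\Psi^k$ solve the equation with $W$ projected onto its first $k$ cosine modes. The variational It\^o formula, applied to smooth convex approximations of $\|(\Psi^k)^-\|_2^2$, gives
\[
\E\|\Psi^k(t)^-\|_2^2\le C_k\int_0^t\E\|\Psi^k(s)^-\|_2^2\dd s.
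\]
So $\Psi^k\ge0$. The mild equations and the It\^o isometry give
\[
\E\|\Psi^k(t)-\Psi(t)\|_2^2\le C\int_0^t(t-s)^{-1/2}\,\E\|\Psi^k(s)-\Psi(s)\|_2^2\dd s+o_k(t).
\]
Here $C$ does not depend on $k$. The term $o_k$ accounts for the discarded modes, and it tends to zero boundedly by dominated convergence. Gronwall's lemma shows that $\Psi^k(t)\to\Psi(t)$ in $L^2(\Omega\times I)$.
\end{proof}

\begin{proposition}[Existence]\label{prop:existence}
Under Assumption~\ref{ass:coef}, equation \eqref{eq:spde} has a weak solution for every H\"older continuous $u_0\ge0$.
\end{proposition}

\begin{proof}
Let $g_k(a)=\min(\sqrt a,ka,k)$. Replace the noise coefficient by $g_k(u_i^+)\,g_k(\gamma_i(u^+))$, and replace $u_j$ by $u_j^+$ in the off-diagonal drift. The resulting system is Lipschitz and has a unique solution $u^k$. Each component solves an equation of the form in Lemma~\ref{lem:linear}, so it is nonnegative.

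All coefficients are bounded by $C(1+|u|)$, uniformly in $k$. The mild equation therefore gives uniform bounds on all moments and the usual increment estimates. Thus $(u^k)$ is tight in $C([0,\infty)\times I;\R_+^K)$. The coefficients converge locally uniformly, so every limit solves the martingale problem for \eqref{eq:spde}. On an extension of the probability space, such a limit is a weak solution.
\end{proof}

\begin{proposition}[Strict positivity]\label{prop:positive}
Under Assumption~\ref{ass:coef}, let $c_{i0}=0$ for all $i$, and put $S=\sum_iu_i$ for a weak solution $u$. If $s_0=\min_IS(0)>0$, then almost surely $S>0$ on $[0,\infty)\times I$.
\end{proposition}

\begin{proof}
We have $\sum_iu_i\gamma_i(u)\le CS^2$ and $|\sum_{i,j}q_{ij}u_j|\le CS$. So $S$ solves an equation of the form in Lemma~\ref{lem:linear}, with $\Theta=\sum_i\theta_i$ and a white noise $W$ obtained as a predictable unit combination of the $W_i$.

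Let $\tau_k=\inf\{t:\min_IS(t)\le2^{-k}s_0\}$. On $\{\tau_k<\infty\}$, let $\Psi$ solve the same equation with $\Theta=0$, starting from the constant $1$ at time $\tau_k$. By linearity and Lemma~\ref{lem:linear}, $S\ge2^{-k}s_0\Psi$ after $\tau_k$. Moment bounds and Kolmogorov's criterion give a $t_*>0$, depending only on the bounds for $\beta$ and $\varsigma$, such that
\[
\Prob\bigl(\Psi>1/2\text{ on }[\tau_k,\tau_k+t_*]\times I\bigm|\cF_{\tau_k}\bigr)\ge1/2.
\]
So $\tau_{k+1}\ge\tau_k+t_*$ with conditional probability at least $1/2$. By the conditional Borel--Cantelli lemma, $\tau_k\to\infty$ almost surely.
\end{proof}

\end{document}
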